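\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{gatethm}{Theorem \ref{thm:gate}}

\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ia}{\mathcal{I}_a}
\newcommand{\Iv}{\mathcal{I}_v}
\newcommand{\p}{\boldsymbol{p}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vbl}{\mathrm{vbl}}
\newcommand{\cnf}{\mathrm{CNF}}
\newcommand{\thr}{\mathrm{thr}}

\title{The Variable Lov\'asz Local Lemma Is Not Constructive}
\author{Claude}
\date{Autonomous unpublished manuscript}

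\begin{document}

\begin{abstract}
The Moser--Tardos algorithm makes the Lov\'asz Local Lemma (LLL) constructive up to Shearer's bound. For events generated by independent variables, solutions are guaranteed to exist in a larger region. It has been conjectured that some efficient algorithm finds them throughout this region (Szegedy, CSR'13; He, Li and Sun, 2021).

We disprove the conjecture. Finding a solution is NP-hard even when the tight condition of the variable LLL holds with constant slack and the dependency graph has maximum degree $5$. The hardness already appears within a factor $1+\delta$ of Shearer's bound, for every $\delta>0$. When the events are given by oracles and the slack is inverse polynomial, we prove unconditionally that every algorithm needs $2^{m^{\Omega(1)}}$ queries on some systems of $m$ events.

Moreover, the region itself is intractable. Approximating the variable LLL threshold within a certain constant factor is $\Pi_2^p$-hard on bounded-degree graphs, and no algorithm can do it on periodic graphs.

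All these results come from one gadget, a chain of $4$-cycles that transmits a Boolean signal and that no other choice of events can use to amplify the signal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\A=(A_v)_{v\in V}$ be a family of $m$ bad events. The Lov\'asz Local Lemma (LLL) \cite{EL75} gives conditions under which all of them can be avoided. In the abstract setting one is given a \emph{dependency graph} $G$ on $V$, meaning that each event is independent of the family of its non-neighbors, and a vector $\p$ with $\Pr(A_v)\le p_v$. The \emph{abstract interior} $\Ia(G)$ is the set of vectors $\p$ for which these data force $\Pr(\bigcap_v\overline{A_v})>0$. Shearer determined this set in terms of the polynomial
\[
Q(G,\p)=\sum_{I\text{ independent in }G}(-1)^{|I|}\prod_{v\in I}p_v .
\]

\begin{theorem}[\cite{She85}]\label{thm:shearer}
$\p\in\Ia(G)$ if and only if $Q(G[U],\p)>0$ for every $U\subseteq V$.
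\end{theorem}

\medskip
\noindent\underline{Variable Lov\'asz Local Lemma.}
In most applications each event $A_v$ is determined by a subset $\vbl(A_v)$ of a family of independent random variables. We call such a family of events a \emph{system}. A \emph{solution} is an assignment on which no event occurs. The \emph{canonical dependency graph} joins two events when they share a variable. We write $\A\sim(G,\p)$ if events at non-adjacent vertices of $G$ share no variable and $\Pr(A_v)\le p_v$ for all $v$. The \emph{variable interior} $\Iv(G)$ is the set of $\p$ such that the solutions of every system $\A\sim(G,\p)$ have positive probability.\footnote{One may instead require the probabilities to equal $\p$ and the canonical dependency graph to equal $G$. Our theorems hold under that convention too, since the systems that we exhibit have exactly the stated graph and probabilities.}

Thus $\p\in\Iv(G)$ is the tight condition of the LLL in the variable setting. Kolipaka and Szegedy \cite{KS11} found that $\Iv(G)\supsetneq\Ia(G)$ for the $4$-cycle. He, Li, Liu, Wang and Xia \cite{HLLWX17} showed that this happens exactly when $G$ is not chordal.

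\medskip
\noindent\underline{Constructive Lov\'asz Local Lemma.}
The algorithm of Moser and Tardos \cite{MT10} starts from a random assignment and, as long as some event occurs, resamples the variables of such an event. It is efficient on the whole abstract interior.

\begin{theorem}[\cite{KS11}]\label{thm:KS}
If $\A\sim(G,\p)$ and $(1+\eps)\p\in\Ia(G)$, then the Moser--Tardos algorithm finds a solution after at most $m/\eps$ resamplings in expectation.
\end{theorem}

He, Li and Sun \cite{HLS21} proved that on every non-chordal graph the algorithm remains efficient somewhat beyond $\Ia(G)$. They present this as a first step towards a conjecture, for which they cite Szegedy \cite{Sze13}: \emph{some} algorithm is efficient on all of $\Iv(G)$. In other words, a solution could be constructed whenever the variable LLL guarantees that it exists. We measure efficiency as in Theorem~\ref{thm:KS}, so the conjecture asks for a positive answer to the following problem.

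\medskip
\noindent\textit{\textbf{Problem 1}: is there an algorithm that, given a system $\A\sim(G,\p)$ with $(1+\eps)\p\in\Iv(G)$, finds a solution in time polynomial in the size of $\A$ and in $1/\eps$?}

\subsection{Results and contributions}
We answer Problem 1 in the negative. For explicitly given events this requires a complexity assumption, and $\mathrm{P}\ne\mathrm{NP}$ suffices. For events given by oracles no assumption is needed.

\subsubsection{Hardness immediately beyond Shearer's bound}

\begin{theorem}\label{thm:main}
Fix an integer $a\ge14$, and let $\delta=2^{-a}$, $\eps=\delta/40000$ and $k=3a$. In polynomial time one can transform any $3$-CNF formula $\phi$ into a system $\A$ of $O(|\phi|)$ events, each determined by at most $k$ fair bits, whose canonical dependency graph $G$ has maximum degree at most $5$ and whose probability vector $\p$ has the following properties.
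\begin{enumerate}[label=(\alph*)]
\item $\p/(1+\delta)\in\Ia(G)$.
\item If $\phi$ is satisfiable, then $(1+\eps)\p\in\Iv(G)$.
\item A satisfying assignment of $\phi$ can be read off from any solution of $\A$.
\end{enumerate}
The same holds with $\A$ a $k$-CNF formula, $\p=2^{-k}\one$, and $G$ of maximum degree at most $6\cdot2^k$.
\end{theorem}

\begin{corollary}\label{cor:main}
For these $\delta$ and $\eps$, consider the problem of finding a solution of a system $\A\sim(G,\p)$ under the promise that $\p/(1+\delta)\in\Ia(G)$ and $(1+\eps)\p\in\Iv(G)$. It has no polynomial-time algorithm unless $\mathrm{P}=\mathrm{NP}$, and no randomized one unless $\mathrm{RP}=\mathrm{NP}$. Under the Exponential Time Hypothesis it cannot be solved in time $2^{o(m)}$.
\end{corollary}

For $a=14$ we have $\eps>10^{-9}$. Hence Problem 1 has a negative answer even if the running time may depend arbitrarily on $\eps$.

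Together with Theorem~\ref{thm:KS}, the corollary shows that Shearer's bound is a sharp computational threshold. At any constant factor below it, search takes linearly many resamplings. At any constant factor above it, search is NP-hard, even among instances whose solvability is guaranteed with slack by the variable LLL. This is consistent with \cite{HLS21}, where the gain over Shearer's bound depends on $G$ and $\p$.

\subsubsection{An unconditional lower bound}
The Moser--Tardos algorithm only samples variables and evaluates events. In the \emph{oracle model} an algorithm knows the variables, the sets $\vbl(A_v)$ and the vector $\p$. It pays one query to evaluate an event on an assignment of its choice, and all other computation is free.

\begin{theorem}\label{thm:oracle}
There is $c>0$ such that the following holds for infinitely many $m$. There are a graph $G$ on $m$ vertices, a vector $\p$ with $(1+1/m)\p\in\Iv(G)$, and a distribution over systems $\A\sim(G,\p)$ on $\mathrm{poly}(m)$ fair bits, on which every randomized algorithm making at most $2^{m^c}$ queries finds a solution with probability $o(1)$.
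\end{theorem}

With $\Ia(G)$ in place of $\Iv(G)$, an expected $m^2$ resamplings would suffice.

\subsubsection{A gate that works for all choices of events}
Both theorems rest on the following gadget.

\begin{theorem}[gate theorem, informal]\label{thm:gate}
There is an absolute constant $\theta>0$ such that, for arbitrarily small $\eta$, there is a system without solutions that has three distinguished events of probability $\eta$ and the following property. If one of these three probabilities is lowered to $0.9\eta$, then every system on the same graph has a solution, even when the other two are raised to $\theta$.
\end{theorem}

So a small shortage at one input cannot be made up by a far larger surplus at the others. The variable LLL condition of this graph computes a Boolean conjunction.

\subsubsection{Application to thresholds and periodic graphs}
For a finite graph let $\thr(G)=\sup\{t:t\one\in\Iv(G)\}$. For an infinite graph take the infimum over its finite induced subgraphs. A graph or formula is \emph{periodic} if it consists of the $\mathbb{Z}^2$-translates of a finite pattern. Let \textsc{Gap} be the problem of distinguishing
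\[
\thr(G)\ge(1+10^{-9})\,2^{-42}\qquad\text{from}\qquad\thr(G)\le2^{-42}
\]
for graphs of maximum degree at most $6\cdot2^{42}$.

\begin{theorem}\label{thm:threshold}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item \textsc{Gap} is $\Pi_2^p$-hard on finite graphs.
\item \textsc{Gap} is undecidable on periodic graphs.
\item There is a periodic $42$-CNF formula whose canonical dependency graph satisfies $\thr(G)\ge(1+10^{-9})2^{-42}$ and which has no computable satisfying assignment.
\end{enumerate}
\end{theorem}

By (a), unless the polynomial hierarchy collapses to NP, no sufficient condition with efficiently checkable certificates captures the variable LLL up to a factor $1+10^{-9}$.

\begin{remark}
We have not optimized the slack, and we leave open whether some large absolute constant slack makes the problem easy. For uniform probabilities and maximum degree $\Delta\ge3$, a factor $4\ln\Delta$ does. Indeed, put independent events of probability $t$ on the neighbors of a vertex of degree $\Delta$, and put on that vertex the event that none of them occurs. This shows that $t\one\in\Iv(G)$ implies $t<(1-t)^\Delta$, and so $t<(\ln\Delta)/\Delta$. Then $p=t/(4\ln\Delta)$ meets the condition $ep(\Delta+1)\le1$ of \cite{MT10}.
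\end{remark}

\subsection{Technique overview}
Encoding $\phi$ in one system is easy. The difficulty is Theorem~\ref{thm:main}(b), which concerns \emph{all} systems on the graph. An adversary may change the domains, the distributions and the events, and is bound only by $G$ and the probabilities.

Consider four events of probability $1/4$ on a $4$-cycle. They are avoided with probability at least $1/8$, with equality when adjacent events are disjoint. Now multiply one probability by $1+x$. For $x<0$ the guaranteed probability of avoidance rises to $(1-1.5x)/8$. For $x>0$ adjacent events can no longer all be disjoint, and it stays above $(1-1.44x)/8$. We exploit this change of slope.

We join many $4$-cycles into a \emph{wire} through link variables. The signal at a link is the measure of the values that cannot be extended to a solution of the earlier part of the wire. Its nominal value is $s=13/32$. Passing one cycle multiplies the deviation from $s$ by about $s/(1-s)=13/19$ times the slope, and
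\[
1.44\cdot\tfrac{13}{19}<1<1.5\cdot\tfrac{13}{19}.
\]
Whatever the adversary does, a surplus therefore dies out along the wire while a shortage survives. A \emph{gate} consists of up to three wires and one event that reads their last links.

We use one gate for each clause of $\phi$. A variable of $\phi$ acts on its wires only through events of probability $O(\eta)$, far below the surplus $\theta$ that a wire tolerates. Markov's inequality then shows that the adversary cannot take away either truth value of the variable.

\subsection{Related works}
The efficient region of the Moser--Tardos algorithm is studied in \cite{KS11,Har16,HLS21}; see \cite{Sas26} for a recent survey. Deciding satisfiability of bounded-occurrence $k$-CNF formulas becomes NP-hard close to the LLL bound \cite{KST93,GST16}, but those instances carry no guarantee of existence. Harvey and Vondr\'ak \cite{HV20} showed that the LLL can be computationally hard in general probability spaces. Their example meets the classical LLL condition, so it lies outside the variable setting. He et al.\ \cite{HLLWX17} proved that determining the exact variable LLL boundary of an event-variable graph is \#P-hard. That result concerns neither constant gaps nor the search for a solution. Theorem~\ref{thm:threshold}(c) contrasts with the computable LLL of Rumyantsev and Shen \cite{RS13}, which holds under the classical condition with constant slack.

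Several of our ingredients come from earlier work. The cyclic system with disjoint adjacent events appears in \cite{HLS21}. That paper also proves that larger probabilities force a linear amount of intersection. Lemma~\ref{lem:overlap} is a special case of this phenomenon, with a short proof and a better constant. Propagating a forbidden measure along a path follows the analysis of trees in \cite{She85,HLLWX17}, and restoring a signal by iterating a nonlinear map goes back to von Neumann \cite{vN56}. The search problem behind Theorem~\ref{thm:oracle} is in the spirit of that of Yamakawa and Zhandry \cite{YZ22}, with Szemer\'edi's cube lemma \cite{Sze69} as the existence principle.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects definitions and simple facts. Section~\ref{sec:cycle} treats the $4$-cycle, and Section~\ref{sec:gate} proves Theorem~\ref{thm:gate}. Theorems~\ref{thm:main}, \ref{thm:oracle} and~\ref{thm:threshold} are proved in Sections~\ref{sec:hard}, \ref{sec:oracle} and~\ref{sec:threshold} respectively.

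\section{Preliminaries}\label{sec:prelim}

\subsection{Variants and extremal systems}
We say that an event \emph{reads} the variables in $\vbl(A_v)$; it need not depend on all of them. A system is \emph{avoidable} if its solutions have positive probability. A \emph{variant} of $\A$ is any system with the same names of variables and events and the same sets $\vbl(A_v)$. Its domains, distributions and events are arbitrary.

\begin{fact}\label{fact:variant}
Let $G$ be the canonical dependency graph of $\A$. Suppose that the events of every clique of $G$ read a common variable. Then every system $\A'\sim(G,\p')$ is a variant of $\A$ after grouping its variables.
\end{fact}
\begin{proof}
The events that read a given variable of $\A'$ form a clique of $G$. Assign this variable to a variable of $\A$ common to that clique. Merge the variables that receive the same assignment into one.
\end{proof}

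A system is \emph{extremal} if any two events that share a variable are disjoint.

\begin{fact}\label{fact:extremal}
Let $\A$ be extremal, with canonical dependency graph $G$ and probability vector $\p$. If $0\le p'_v<p_v$ for all $v$, then $Q(G,\p')>0$.
\end{fact}
\begin{proof}
Intersect each $A_v$ with the success of a private coin of bias $p'_v/p_v$. The new system is extremal, so by inclusion--exclusion it is avoided with probability $Q(G,\p')$. It is avoided whenever all the coins fail.
\end{proof}

\subsection{From systems to formulas}
Let $\A$ consist of nonempty events, each reading at most $k$ fair bits. Let $G$ be its canonical dependency graph and $\p$ its probability vector. Add private bits so that every event reads exactly $k$ bits. Replace $A_v$ by $2^kp_v$ clauses, one excluding each assignment of these bits on which $A_v$ occurs. Call the resulting $k$-CNF formula $\cnf(\A)$. Apart from the private bits it has the same solutions as $\A$. Its canonical dependency graph $G'$ arises from $G$ by replacing each vertex $v$ with a clique of size $2^kp_v$ and each edge with a complete bipartite graph.

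\begin{fact}\label{fact:cnf}
If $\lambda\p\in\Iv(G)$, then $\lambda2^{-k}\one\in\Iv(G')$. If $Q(G,\p')>0$ for all $0\le\p'\le\lambda\p$, then $\lambda2^{-k}\one\in\Ia(G')$.
\end{fact}
\begin{proof}
For the first claim, replace the events of each clique by their union. For the second, $Q(G'[U],\lambda2^{-k}\one)=Q(G,\p')$, where $p'_v\le\lambda p_v$ is the total weight of $U$ in the clique of $v$. Now apply Theorem~\ref{thm:shearer}.
\end{proof}

\subsection{Normal variables}
A clause of a $3$-CNF formula has one, two or three literals. Call a Boolean variable \emph{normal} if it has at most two positive occurrences and at most one negative occurrence. Any variable $x$ can be \emph{normalized} in the standard way \cite{Tov84}. Replace its occurrences by distinct copies $x_1,\dots,x_d$. If $d\ge2$, add the clauses $\neg x_i\vee x_{i+1}$, with indices modulo $d$, which force the copies to be equal. Finally, replace each copy that has two negative occurrences by its negation. Normalizing all variables increases the size of the formula by a constant factor.

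\subsection{Parameters}\label{sec:param}
Throughout the paper
\[
s=\tfrac{13}{32},\qquad\bar s=1-s=\tfrac{19}{32},\qquad\theta=2^{-11}.
\]
The construction depends on two parameters $\eta$ and $\gamma$, where $\eta$ is a power of $1/2$ and
\[
\eta\le\theta/8,\qquad0<\gamma\le\eta/20 .
\]
We put $\eps=\gamma/2000$, and let $L$ be the least integer with $0.99^L\theta\le\gamma/5$.

\section{Lower bound on the intersection in a $4$-cycle}\label{sec:cycle}

In this section $X_1,\dots,X_4$ are arbitrary independent random variables, and $A_i$ is an event determined by $(X_i,X_{i+1})$, with indices modulo $4$. Let $Z$ be the probability that no $A_i$ occurs. We prove the following two bounds.

\begin{lemma}\label{lem:cycle}
Suppose that $\Pr(A_i)\le(1+x_i)/4$ for $i=1,\dots,4$.
\begin{enumerate}[label=(\alph*)]
\item If all $x_i\in[-1,1]$, then $8Z\ge1-1.5\sum_ix_i+\frac12(x_1x_3+x_2x_4)$.
\item If all $x_i\in[0,\frac16]$, then $8Z\ge1-1.44\sum_ix_i$.
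\end{enumerate}
\end{lemma}

The improvement in (b) comes from the intersections of adjacent events.

\begin{lemma}\label{lem:overlap}
If $\Pr(A_i)=p_i\ge1/4$ for all $i$, then
\[
\sum_i\Pr(A_{i-1}\cap A_i)\ge\frac1{16}\sum_i\big(\sqrt{4p_i}-1\big).
\]
\end{lemma}
\begin{proof}
Let $f_i=\Pr(A_i\mid X_i)$ and $g_i=\Pr(A_i\mid X_{i+1})$. Put $h(t)=\min\{1,4t\}$ and $\sigma_i=\E h(f_i)+\E h(g_i)$.

Fix $i$, and let $a=\Pr(f_i\ge\frac14)$ and $b=\Pr(g_i\ge\frac14)$. As $f_i$ and $g_i$ are independent,
\[
p_i\le ab+\E\big[f_i\one_{f_i<1/4}\big]+\E\big[g_i\one_{g_i<1/4}\big]=ab+\frac{\sigma_i-a-b}{4}.
\]
The number $u=a+b$ lies in $[0,\sigma_i]$, and $4ab\le u^2$. By convexity in $u$,
\[
4p_i\le u^2-u+\sigma_i\le\max\{\sigma_i,\sigma_i^2\}.
\]
Since $4p_i\ge1$, it follows that $\sigma_i\ge1$, and then that $\sigma_i\ge\sqrt{4p_i}$.

Given $X_i$, the events $A_{i-1}$ and $A_i$ are independent. Hence $\Pr(A_{i-1}\cap A_i)=\E[g_{i-1}f_i]$. Since $h$ takes values in $[0,1]$,
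\[
h(g_{i-1})+h(f_i)-1\le h(g_{i-1})h(f_i)\le16\,g_{i-1}f_i .
\]
Taking expectations and summing over $i$ gives $\sum_i(\sigma_i-1)\le16\sum_i\Pr(A_{i-1}\cap A_i)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cycle}]
Append to each $X_i$ an independent coordinate uniform on $[0,1]$, and use it to enlarge $A_i$ to probability exactly $p_i=(1+x_i)/4$. This does not increase $Z$. Let $W=(A_1\cup A_3)\cap(A_2\cup A_4)$. Opposite events are independent, so
\[
Z=(1-p_1)(1-p_3)+(1-p_2)(1-p_4)-1+\Pr(W).
\]
Equivalently,
\[
8Z=1-1.5\sum_ix_i+\tfrac12(x_1x_3+x_2x_4)+8\Pr(W).
\]
This proves (a). For (b), note that $W$ contains each of the four events $A_{i-1}\cap A_i$. Also $\sqrt{1+x}\ge1+0.48x$ on $[0,\frac16]$. Lemma~\ref{lem:overlap} gives
\[
8\Pr(W)\ge2\sum_i\Pr(A_{i-1}\cap A_i)\ge\frac18\sum_i\big(\sqrt{1+x_i}-1\big)\ge0.06\sum_ix_i .\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:gate}}\label{sec:gate}

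We first define the gate. We then follow the signal through one cell of an arbitrary variant, and finally iterate this estimate.

\subsection{Wires and gates}

\begin{definition}[Wire]
A wire has link variables $Y_0,\dots,Y_L$, uniform on $\{0,\eta,2\eta,\dots,1-\eta\}$, and fair bits $X_{j,i}$ for $1\le j\le L$ and $i$ modulo $4$. Its events are as follows.
\[
\begin{array}{lll}
\text{event}&\text{occurs when}&\text{probability}\\ \hline
B&Y_0<s-\eta&s-\eta\\
T&Y_0=s-\eta&\eta\\
A_{j,1}&X_{j,1}=1,\ X_{j,2}=0\text{ and }Y_{j-1}\ge s&\bar s/4\\
A_{j,i}\ (i=2,3,4)&X_{j,i}=1\text{ and }X_{j,i+1}=0&1/4\\
H_j&X_{j,1}=X_{j,2}=X_{j,3}=X_{j,4}\text{ and }Y_j<s&s/8
\end{array}
\]
We call $T$ the \emph{trigger}. The events $A_{j,1},\dots,A_{j,4},H_j$ form \emph{cell $j$}.
\end{definition}

\begin{definition}[Gate]
A gate consists of $r\in\{1,2,3\}$ wires on disjoint variables and one more event $K$, which occurs when $Y_L\ge s$ in every wire. Thus $\Pr(K)=\bar s^{\,r}$.
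\end{definition}

A variant of a gate is \emph{admissible} if every event other than the triggers has at most $1+\eps$ times its original probability.

\subsection{Passing one cell}
Fix a wire in an admissible variant. Call a value $y$ of $Y_j$ \emph{blocked} if, conditioned on $Y_j=y$, the probability of avoiding $B$, $T$ and cells $1,\dots,j$ is zero. Let $d_j$ be the probability that $Y_j$ is blocked.

\begin{lemma}\label{lem:cell}
Let $1\le j\le L$.
\begin{enumerate}[label=(\alph*)]
\item If $d_{j-1}\le s+\xi$ with $0\le\xi\le\theta$, then $d_j\le s+0.99\xi+4\eps$.
\item If $d_{j-1}\le s-\gamma$, then $d_j\le s-\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (b) put $\xi=-\gamma$. Let $\Pr'$ be the product measure obtained by conditioning $Y_{j-1}$ to be unblocked. The only event of cell $j$ that reads $Y_{j-1}$ is $A_{j,1}$, and
\[
\Pr'(A_{j,1})\le\frac{(1+\eps)\bar s}{4(\bar s-\xi)}=\frac{1+x}{4},\qquad\text{where } x=\frac{\xi+\eps\bar s}{\bar s-\xi}.
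\]
Let $\Gamma$ be the event that none of $A_{j,1},\dots,A_{j,4}$ occurs, and let $Z=\Pr'(\Gamma)$. Regard $(X_{j,1},Y_{j-1})$ as one variable. Then Lemma~\ref{lem:cycle} applies to $Z$ with $(x_1,x_2,x_3,x_4)=(x,\eps,\eps,\eps)$.

Cell $j$ shares only $Y_{j-1}$ with the earlier events. So $y$ is unblocked whenever $\Pr'(\Gamma\setminus H_j\mid Y_j=y)>0$. Since $\Gamma$ is independent of $Y_j$, every blocked $y$ therefore has $\Pr'(H_j\mid Y_j=y)\ge Z$. Hence $d_jZ\le\Pr'(H_j)=\Pr(H_j)$, which gives
\begin{equation}\label{eq:step}
d_j\le\frac{(1+\eps)s}{8Z}.
\end{equation}

(a) We have $\bar s-\xi\ge0.5932$, so $0\le x\le1.686\xi+2\eps$. By Lemma~\ref{lem:cycle}(b), $8Z\ge1-z$ with $z=2.43\xi+8\eps<0.002$. By \eqref{eq:step},
\[
d_j-s\le\frac{s(z+\eps)}{1-z}\le0.4071\,(2.43\xi+9\eps)\le0.99\xi+4\eps .
\]

(b) We have $\bar s+\gamma\le0.5943$, so $-1\le x\le-1.68\gamma+\eps$. By Lemma~\ref{lem:cycle}(a),
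\[
8Z\ge1-1.5x-5\eps\ge1+2.52\gamma-6.5\eps\ge1+2.5\gamma .
\]
Since $2.5s=1+\frac1{64}$,
\[
(s-\gamma)(1+2.5\gamma)=s+\gamma\big(\tfrac1{64}-2.5\gamma\big)\ge(1+\eps)s .
\]
Now \eqref{eq:step} gives $d_j\le s-\gamma$.
\end{proof}

\subsection{Putting the pieces together}

\begin{gatethm}[formal version]
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item A gate is extremal and has no solution.
\item An admissible variant of a gate is avoidable if every trigger has probability at most $\theta$ and some trigger has probability at most $\eta-2\gamma$.
\end{enumerate}
\end{gatethm}
\begin{proof}
(a) The events $A_{j,i}$ and $A_{j,i+1}$ disagree on $X_{j,i+1}$, and $H_j$ is disjoint from every $A_{j,i}$. Events that share a link variable require it to lie in disjoint sets. So the gate is extremal.

Suppose that an assignment avoids all events of a wire. Avoiding $B$ and $T$ forces $Y_0\ge s$. If $Y_{j-1}\ge s$, then avoiding the events $A_{j,i}$ forces $X_{j,1}\le X_{j,2}\le X_{j,3}\le X_{j,4}\le X_{j,1}$. Avoiding $H_j$ then forces $Y_j\ge s$. Thus $Y_L\ge s$. If this holds in every wire, then $K$ occurs.

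(b) In each wire
\[
d_0\le\Pr(B)+\Pr(T)\le s-\eta+\eps+\Pr(T)\le s+\theta .
\]
The numbers $\xi_j=400\eps+0.99^j(\theta-400\eps)$ lie in $[0,\theta]$ and satisfy $\xi_0=\theta$ and $\xi_j=0.99\xi_{j-1}+4\eps$. By Lemma~\ref{lem:cell}(a) and the choice of $L$, every wire has $d_L\le s+\xi_L\le s+0.4\gamma$. The wire with $\Pr(T)\le\eta-2\gamma$ has $d_0\le s-\gamma$, and so $d_L\le s-\gamma$ by Lemma~\ref{lem:cell}(b).

Put $u=\gamma/\bar s$. The probability that the last links of all wires are unblocked is at least
\[
(\bar s+\gamma)(\bar s-0.4\gamma)^{r-1}\ge\bar s^{\,r}(1+u)(1-0.8u)\ge\bar s^{\,r}(1+0.1u)>(1+\eps)\bar s^{\,r}\ge\Pr(K).
\]
So with positive probability the last links are unblocked and $K$ does not occur. Given such values, the wires are independent and each is avoided with positive probability.
\end{proof}

\section{The variable LLL is not constructive}\label{sec:hard}

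In this section we connect gates into networks and prove Theorem~\ref{thm:main}.

\subsection{Networks}

\begin{definition}[Network]
A network consists of gates on disjoint variables, further variables called \emph{selectors}, and possibly further events called \emph{guards}. Guards read only selectors, and no two guards read the same selector. Each wire $e$ is attached to one selector $S_e$ and is \emph{active} on a prescribed nonempty set of values of $S_e$. Its trigger is replaced by the event
\[
T_e=\{Y_0=s-\eta\}\cap\{e\text{ is active}\}.
\]
\end{definition}

Fix a network with canonical dependency graph $G$ and probability vector $\p$. A variant of the network is \emph{admissible} if its probabilities are at most $(1+\eps)\p$. In such a variant let $\tau_e=\Pr(T_e\mid S_e)$, which is a function of $S_e$. We call $e$ \emph{low} if $\tau_e\le\eta-2\gamma$, and \emph{overloaded} if $\tau_e>\theta$. Note that $\eta-2\gamma\ge0.9\eta$ and $\theta\ge8\eta$.

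\begin{lemma}\label{lem:network}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item In every solution of the network, each gate has an inactive wire.
\item Suppose that in every admissible variant the following holds with positive probability: no guard occurs, no wire is overloaded, and each gate has a low wire. Then $(1+\eps)\p\in\Iv(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is Theorem~\ref{thm:gate}(a). For (b) we first check the hypothesis of Fact~\ref{fact:variant}. A clique containing a guard or two triggers consists of triggers attached to one selector and possibly the guard reading that selector. Any other clique lies in one of the sets
\[
\{B,T,A_{1,1}\},\qquad\{H_j,A_{j,i},A_{j,i+1}\},\qquad\{H_j,A_{j+1,1}\},\qquad\{H_L,K\}.
\]
These read $Y_0$, $X_{j,i+1}$, $Y_j$ and $Y_L$ respectively. So it suffices to show that every admissible variant is avoidable.

Condition on values of the selectors with the stated property. The gates become independent admissible variants of gates, with trigger probabilities $\tau_e$. Each is avoidable by Theorem~\ref{thm:gate}(b).
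\end{proof}

The \emph{network of a $3$-CNF formula} has one gate for each clause, with one wire for each literal of the clause. A normal variable $x$ is represented by an \emph{ordinary selector}. This consists of two fair bits, encodes $x=0$ exactly when both bits are $0$, and is read by no guard. The wires of the occurrences of $x$ are attached to it, and a wire is active when its literal is false. So a positive occurrence has a trigger of probability $\eta/4$, and a negative occurrence has one of probability $3\eta/4$.

\begin{lemma}\label{lem:selector}
Fix an admissible variant, a variable $x$ with an ordinary selector, and $b\in\{0,1\}$. With positive probability, no wire of this selector is overloaded and all its wires whose literals are true under $x=b$ are low.
\end{lemma}
\begin{proof}
Since $x$ is normal, the sum of $\tau_e$ over its occurrences of either one sign has expectation at most $(1+\eps)\frac34\eta\le0.76\eta$. Apply Markov's inequality with threshold $0.9\eta$ to the true literals, and with threshold $8\eta$ to the false ones. The probability of failure is at most $0.76/0.9+0.76/8<1$.
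\end{proof}

\subsection{The distance to Shearer's bound}

\begin{lemma}\label{lem:shearer}
Consider the network of a formula in which all selectors are ordinary. Then $Q(G,\p')>0$ for all $0\le\p'\le\p/(1+\eta)$.
\end{lemma}
\begin{proof}
The triggers of one selector form a clique, so $Q$ is an affine function of the vector of their weights. This vector has sum at most $\frac54\eta/(1+\eta)$. It is a convex combination of vectors that have the same sum and at most one nonzero entry. Treating the selectors one at a time, we may assume that each has at most one trigger of nonzero weight, and that this weight is at most $\frac54\eta/(1+\eta)$.

The edges between triggers are now irrelevant, so $Q$ is a product of one factor for each gate. In the graph of a gate, $B$ and $T$ are adjacent and have the same other neighbors. Hence the factor depends on their weights only through their sum, which is at most
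\[
\frac{s+\eta/4}{1+\eta}<s .
\]
Split this sum so that $B$ has weight less than $s-\eta$ and $T$ has weight less than $\eta$. Every weight is then strictly less than the corresponding probability in the gate. The factor is positive by Theorem~\ref{thm:gate}(a) and Fact~\ref{fact:extremal}.
\end{proof}

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\eta=\delta$ and $\gamma=\eta/20$. The conditions of Section~\ref{sec:param} hold, and $\eps=\delta/40000$. Normalize all variables of $\phi$, and let $\A$ be the network of the resulting formula, with ordinary selectors. As $L$ is a constant, $\A$ has $O(|\phi|)$ events. A link variable consists of $a$ fair bits, so every event reads at most $3a$ bits. The events $A_{1,1}$ and $H_j$ have five neighbors, and no event has more.

Part (a) follows from Lemma~\ref{lem:shearer} and Theorem~\ref{thm:shearer}.

For (b), fix a satisfying assignment and an admissible variant. Apply Lemma~\ref{lem:selector} to each variable with its value in this assignment. The selectors are independent. So with positive probability no wire is overloaded and the wires of all true literals are low. Every clause has a true literal, and Lemma~\ref{lem:network}(b) applies.

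For (c), Lemma~\ref{lem:network}(a) says that the truth values encoded by the selectors satisfy every clause.

The statement about $k$-CNF formulas follows by passing to $\cnf(\A)$ and using Fact~\ref{fact:cnf}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Given $\phi$, run the supposed algorithm on $\A$ up to its time bound, and accept if it returns a solution. If $\phi$ is satisfiable, the promise holds by (a) and (b). Otherwise there is no solution, by (c). This decides $3$-SAT, with one-sided error in the randomized case. Finally $m=O(|\phi|)$, and under the Exponential Time Hypothesis $3$-SAT cannot be decided in time $2^{o(|\phi|)}$, where $|\phi|$ is the number of clauses \cite{IPZ01}.
\end{proof}

\section{Lower bound in the oracle model}\label{sec:oracle}

In this section we prove Theorem~\ref{thm:oracle}. Let $t$ be a large integer, $q=2^t$ and $n=2q$. A \emph{flat} is an affine subspace of $\F_2^n$ of dimension $t$, so it has $q$ points. We use two lemmas: dense sets contain flats, and such flats are hard to find.

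\begin{lemma}\label{lem:flat}
Every subset of $\F_2^n$ of density at least $1/4$ contains a flat.
\end{lemma}
\begin{proof}
Let $R$ be a set of density $\alpha$ and size at least $2$ in a vector space over $\F_2$. Then $\sum_{h\ne0}|R\cap(R+h)|=|R|(|R|-1)\ge|R|^2/2$. So for some $h\ne0$, the cosets of $\{0,h\}$ contained in $R$ have density at least $\alpha^2/2$ in the quotient space.

After $j$ such steps from density $1/4$, the density is at least $2\cdot8^{-2^j}$ in dimension $n-j$. For $j<t$ the set has at least two elements, since $n\ge j+3\cdot2^j$. Hence $t$ steps can be made. Any element of the final set is a flat inside the original set.
\end{proof}

\begin{lemma}\label{lem:query}
Let $D$ be a uniformly random subset of $\F_2^n$ of size $2^n/8$. An algorithm making at most $N=\lfloor2^{q/(20(t+1))}\rfloor$ membership queries to $D$ queries all points of a flat disjoint from $D$ with probability $o(1)$ as $t\to\infty$.
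\end{lemma}
\begin{proof}
We may assume that the algorithm is deterministic and makes $N$ distinct queries. Suppose that it succeeds. Go through the points of the flat in the order in which they were queried, and keep each point that is outside the affine span of the earlier ones. This gives times $i_0<\dots<i_t$ whose queries span the flat. The points of the flat queried before time $i_t$ lie in an affine subspace of dimension $t-1$, so at least $q/2$ points are still unqueried.

Fix the times $i_0,\dots,i_t$, and condition on the answers before time $i_t$. These determine the flat. Any $q/2$ given unqueried points all miss $D$ with probability at most
\[
\Big(\frac{(7/8)\,2^n}{2^n-N}\Big)^{q/2}\le0.9^{q/2}.
\]
A union bound over the times gives $N^{t+1}\,0.9^{q/2}\le2^{0.05q-0.07q}=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Let $\beta=1/(1000n)$. Let $\eta$ be the largest power of $1/2$ with $\eta\le\beta\theta$, and let $\gamma=\beta\eta/2$. The conditions of Section~\ref{sec:param} hold, with $1/\eps=O(n^2)$ and $L=O(\log n)$.

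\smallskip
\noindent\underline{The network.}
Take Boolean variables $z_{ij}$, $w^0_{ij}$ and $w^1_{ij}$ for $1\le i,j\le n$. Consider the condition that one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $w^0_{ij}=w^1_{ij}=1$ for some $i,j$;
\item there are a set $I$ of $q$ indices and a flat $\{c_i:i\in I\}$ such that $w^{c_{ij}}_{ij}=1$ for all $i\in I$ and all $j$.
\end{enumerate}
This is an NP predicate of $w$. By the Cook--Levin theorem there is a $3$-CNF formula of size $\mathrm{poly}(n)$, in $w$ and auxiliary variables, that can be satisfied for exactly the $w$ meeting the condition. Add the clauses
\begin{equation}\label{eq:link}
\neg w^b_{ij}\vee[z_{ij}=b]\qquad(1\le i,j\le n,\ b\in\{0,1\}).
\end{equation}
Normalize all variables except the $z_{ij}$, and form the network of this formula with ordinary selectors for the normalized variables. The selector of $z_{ij}$ is the fair bit $z_{ij}$ itself. It has two wires $e^0_{ij}$ and $e^1_{ij}$, where $e^b_{ij}$ belongs to the literal $[z_{ij}=b]$ and is active when that literal is false.

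For each $i$ add a guard that occurs when the row $z_i=(z_{i1},\dots,z_{in})$ lies in $D$, where $D$ is as in Lemma~\ref{lem:query}. Each guard has probability $1/8$, and $(G,\p)$ does not depend on $D$.

\smallskip
\noindent\underline{We have $(1+\eps)\p\in\Iv(G)$.}
Fix an admissible variant. By Markov's inequality,
\begin{equation}\label{eq:markov}
\Pr(e^b_{ij}\text{ is not low})\le\frac{1+\eps}{2(1-\beta)}\le\frac12+\beta,
\qquad
\Pr(e^b_{ij}\text{ is overloaded})\le\beta .
\end{equation}
Call row $i$ \emph{good} if its guard does not occur and none of its $2n$ wires is overloaded. This has probability at least $1-(1+\eps)/8-2n\beta\ge0.87$. Different rows are independent.

It suffices to find a fixed $w$ satisfying (i) or (ii) such that, with positive probability, all rows are good and $e^b_{ij}$ is low whenever $w^b_{ij}=1$. Indeed, extend such a $w$ to the auxiliary variables and apply Lemma~\ref{lem:selector} to all ordinary selectors. Then each gate has a low wire, and Lemma~\ref{lem:network}(b) applies.

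Suppose first that for some $i,j$, with positive probability, row $i$ is good and both $e^0_{ij}$ and $e^1_{ij}$ are low. Then take $w^0_{ij}=w^1_{ij}=1$ and set the rest of $w$ to $0$.

Suppose now that there are no such $i,j$, and fix a row $i$. Let $u_j$ be the probability that both wires of $z_{ij}$ are low, and $v_j$ the probability that neither is. By assumption $\prod_j(1-u_j)\ge0.87$. By \eqref{eq:markov}, $v_j\le u_j+2\beta$, and so
\[
\prod_j(1-v_j)\ge0.87-2n\beta\ge0.86 .
\]
Thus with probability at least $0.73$ the row is good and each $z_{ij}$ has exactly one low wire $e^{c_j}_{ij}$. We then say that the row \emph{spells} $c\in\F_2^n$. By \eqref{eq:markov}, a given $c$ is spelled with probability at most $(\frac12+\beta)^n\le1.01\cdot2^{-n}$. So the set $R_i$ of strings that row $i$ spells with positive probability has density at least $5/8$.

Let $\alpha$ be the density of the set of strings that lie in at least $q=n/2$ of the sets $R_i$. Then $\frac58\le\alpha+\frac12(1-\alpha)$, so $\alpha\ge\frac14$. By Lemma~\ref{lem:flat} this set contains a flat. Greedily assign its $q$ points to distinct rows, so that the point $c_i$ assigned to row $i$ lies in $R_i$. Take $w^{c_{ij}}_{ij}=1$ for these rows and all $j$, and set the rest of $w$ to $0$. This $w$ is as required.

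\smallskip
\noindent\underline{Solutions are hard to find.}
By Lemma~\ref{lem:network}(a), a solution of the network satisfies the formula. The clauses \eqref{eq:link} exclude (i). So (ii) holds, and they force $c_i=z_i$ for $i\in I$. As no guard occurs, these rows form a flat disjoint from $D$.

Evaluating an event takes at most one query to $D$, and $q$ more queries cover the flat. By Lemma~\ref{lem:query}, an algorithm with at most $N-q$ queries succeeds with probability $o(1)$.

Finally, add isolated events of probability $1/4$ on new bits until $m\ge1/\eps$. Then $(1+1/m)\p\in\Iv(G)$ and $m=\mathrm{poly}(n)$. Hence $N-q\ge2^{m^c}$ for some constant $c>0$ and all large $t$.
\end{proof}

\section{Application to thresholds and periodic graphs}\label{sec:threshold}

In this section $\eta=2^{-14}$, $\gamma=\eta/20$ and $k=42$, so that $\eps>10^{-9}$.

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(a)]
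Deciding whether $\forall\boldsymbol{u}\,\exists\boldsymbol{x}\,\phi(\boldsymbol{u},\boldsymbol{x})$ holds for a $3$-CNF formula $\phi$ is $\Pi_2^p$-complete \cite{Sto76,Wra76}. Replace each universal variable $u$ in $\phi$ by a new existential variable $u'$, and add the clauses $u\vee\neg u'$ and $\neg u\vee u'$. Then normalize the existential variables. Each universal variable now occurs once with each sign.

Form the network of this formula, with ordinary selectors for the existential variables. Give each universal literal $\ell$ its own selector $S_\ell$ of two fair bits, and let its wire be active when $S_\ell=00$. For each universal $u$ add a guard reading $S_u$ and $S_{\neg u}$. Given an assignment $\sigma$ of the universal variables, let this guard be the event $S_\ell\ne00$, where $\ell\in\{u,\neg u\}$ is the literal that is false under $\sigma$. Call the network $\A_\sigma$. Its graph $G$ and vector $\p$ do not depend on $\sigma$. Neither does the graph $G'$ of $\cnf(\A_\sigma)$, which is the output of the reduction.

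Suppose that the quantified formula is false, and let $\sigma$ have no satisfying extension. In a solution of $\A_\sigma$ the guards would make the wires of all false universal literals active. Lemma~\ref{lem:network}(a) would then give a satisfying extension of $\sigma$. So $\cnf(\A_\sigma)$ is unsatisfiable, and $\thr(G')\le2^{-42}$.

Suppose that the quantified formula is true, and fix an admissible variant. For a universal $u$, the guard has probability at most $0.76$, and each of the two triggers has probability at most $0.26\eta$. We use Markov's inequality and the independence of $S_u$ and $S_{\neg u}$. The probability that the guard occurs, or that neither wire is low, or that a wire is overloaded, is at most
\[
0.76+(0.26/0.9)^2+2\cdot0.26/8<1 .
\]
So there is $\ell\in\{u,\neg u\}$ such that, with positive probability, the guard does not occur, neither wire is overloaded, and the wire of $\ell$ is low. Make these literals true, extend to a satisfying assignment, and apply Lemmas~\ref{lem:selector} and~\ref{lem:network}(b). We get $(1+\eps)\p\in\Iv(G)$. By Fact~\ref{fact:cnf}, $\thr(G')\ge(1+\eps)2^{-42}$.
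\end{proof}

For periodic graphs we use two theorems on tilings of the plane by a finite set of Wang tiles. It is undecidable whether a given set admits a tiling \cite{Ber66}. There is a set that admits a tiling but no computable tiling \cite{Mye74}.

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(b) and (c)]
Given a tile set, take a variable for each position in $\mathbb{Z}^2$ and each tile. Write clauses saying that every position has at least one chosen tile, and that tiles chosen at adjacent positions match. Split long clauses with auxiliary variables and normalize, making the same choices at every position. The resulting periodic $3$-CNF formula $\phi$ is satisfiable if and only if a tiling exists. A satisfying assignment gives a tiling by taking the first chosen tile at each position.

Let $\A$ be the network of $\phi$ with ordinary selectors, let $\Psi=\cnf(\A)$, and let $G'$ be the canonical dependency graph of $\Psi$. Both $\Psi$ and $G'$ are periodic, and their patterns can be computed from the tile set.

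Every finite part of $\Psi$ is contained in the formula built from a finite part of $\phi$. If a tiling exists, Theorem~\ref{thm:main}(b) therefore gives $\thr(G')\ge(1+\eps)2^{-42}$. If no tiling exists, then by compactness some finite part of $\phi$ is unsatisfiable. By Theorem~\ref{thm:main}(c) so is a finite part of $\Psi$, and $\thr(G')\le2^{-42}$. This proves (b).

For (c), take the tile set of \cite{Mye74}. From a computable satisfying assignment of $\Psi$ we could read off a computable satisfying assignment of $\phi$, and hence a computable tiling.
\end{proof}

\end{document}
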